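\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\large Transversal Heteroclinic Connections between Lyapunov Orbits in the Planar Restricted Circular Three Body Problem for All Small Masses -- An Analytic Proof}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the planar restricted circular three-body problem with any sufficiently small mass ratio $\mu$. Without computer assistance we continue the Lyapunov families of $L_1$ and $L_2$ from the libration points to second species orbits. We prove that they are joined by transversal heteroclinic orbits for every Jacobi constant in $[C_0,\,3-K\mu^{2/3}]$, where $C_0$ is any number above the value $1.40\ldots$ at which the limiting $L_1$ family hits the Sun. We also obtain a hyperbolic symbolic dynamics on four symbols. For the parameters of the comet {\em Oterma} we deduce transversality from the covering relations of Wilczak and Zgliczy\'nski.
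\end{abstract}

\section{Introduction and statement of results}

Koon, Lo, Marsden and Ross \cite{KLMR} explained the resonance transitions of some comets of Jupiter by numerically observed transversal connections between the Lyapunov orbits around $L_1$ and $L_2$. Wilczak and Zgliczy\'nski \cite{WZ1} proved with a computer that such connections, and a symbolic dynamics built on them, exist for one pair of parameters, that of the comet {\em Oterma}. They did not prove transversality.

Our goal is to obtain this picture, with transversality and without a computer, for all small masses and on an interval of energies that does not shrink with the mass.

In rotating coordinates the Sun, of mass $1-\mu$, is at $(-\mu,0)$ and Jupiter, of mass $\mu$, is at $(1-\mu,0)$. If $r_1,r_2$ are the distances from the comet to these bodies, the planar restricted circular three-body problem (PCR3BP) reads
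\begin{equation}\label{eq:pcr}
\ddot x-2\dot y=\Omega_x,\quad \ddot y+2\dot x=\Omega_y,\qquad
\Omega=\frac{x^2+y^2}{2}+\frac{1-\mu}{r_1}+\frac{\mu}{r_2}+\frac{\mu(1-\mu)}2 .
\end{equation}
It preserves the Jacobi constant $C=2\Omega-\dot x^2-\dot y^2$. Transversality and hyperbolicity always refer to a level of $C$. The points $L_1$ and $L_2$ lie on the two sides of Jupiter and have Jacobi constants $C_i=3+O(\mu^{2/3})$. A local family of periodic orbits issues from each of them. We say that a periodic orbit {\em belongs to the Lyapunov family of $L_i$} if a continuous path of periodic orbits joins it to this local family.

For $\mu=0.0009537$, $C=3.03$ the paper \cite{WZ1} gives orbits $L_1^*,L_2^*$, heteroclinic connections in both directions, and homoclinic orbits to $L_1^*$ in the interior region and to $L_2^*$ in the exterior region. It also gives a symbolic dynamics on four symbols, with transitions in the graph
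\begin{equation}\label{eq:graph}
S\to S,L_1,\quad L_1\to S,L_1,L_2,\quad L_2\to L_1,L_2,X,\quad X\to L_2,X .
\end{equation}
We know of the following related results.
\begin{itemize}
\item At or near the Oterma parameters there are further computer assisted proofs \cite{WZ2,KS,Ca}. In particular \cite{Ca} gives transversal homoclinic orbits to $L_1^*$.
\item Murray and Mireles James \cite{MM} verified by computer transversal heteroclinic cycles in Hill's problem at two values of its Jacobi constant. For small $\mu$ these persist in two unquantified windows of $C$, of length $O(\mu^{2/3})$.
\item For small $\mu$ and $C$ slightly below $C_i$, homoclinic orbits are studied in \cite{LMS} and by Liu and Salom\~ao \cite{LS}. The latter also show that {\em if} one heteroclinic orbit exists there, then transversal ones exist.
\end{itemize}

Let $C_S=1.40\ldots$ be the root in $(1,2)$ of
\begin{equation}\label{eq:CS}
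\pi C^{3/2}+\arccos(1-C)-\sqrt{C(2-C)}=2\pi .
\end{equation}
Collisions with Jupiter are understood to be regularized. Our main results are the following two theorems.

\begin{thm}\label{thm:het}
For every $C_0\in(C_S,3)$ there are $K,\mu_0>0$ such that for
\[
0<\mu<\mu_0,\qquad C_0\le C\le 3-K\mu^{2/3}
\]
the PCR3BP has hyperbolic periodic orbits $L_1^*(C)$, $L_2^*(C)$, continuous in $C$, with the following properties.
\begin{enumerate}
\item $L_i^*(C)$ belongs to the Lyapunov family of $L_i$.
\item There are transversal heteroclinic orbits from $L_1^*(C)$ to $L_2^*(C)$ and from $L_2^*(C)$ to $L_1^*(C)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:symb}
Let $I\subset(C_S,3)$ be a compact interval. For all small $\mu$ and all $C\in I$ there is a hyperbolic invariant set on which a Poincar\'e map is conjugate to the full shift on the symbols $S,L_1,L_2,X$. The constant sequence $L_i$ corresponds to $L_i^*(C)$. The symbol $S$ stands for one counterclockwise turn around the Sun in the rotating frame, with semi-major axis less than $1$. The symbol $X$ stands for one clockwise turn, with semi-major axis greater than $1$. In particular $L_1^*(C)$ has a transversal interior homoclinic orbit and $L_2^*(C)$ has a transversal exterior one.
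\end{thm}

The bound $C_S$ is natural, because the limit of $L_1^*(C)$ as $\mu\to0$ reaches the Sun when $C\downarrow C_S$. Regularization matters only near one value $C_J\approx2.919$, where the limit of $L_2^*(C)$ meets Jupiter head-on. More precisely, for any $\eta>0$ the constants can be chosen so that, if $|C-C_J|\ge\eta$, there is no collision on the orbits of Theorem~\ref{thm:het} or on those of Theorem~\ref{thm:symb} that obey (\ref{eq:graph}).

The theorems do not reach the window $3-K\mu^{2/3}<C<C_2$, in which the Hill region has necks for $C$ above about $3$. We continue the Lyapunov families through this window, but we prove neither hyperbolicity nor connections in it. In particular the Oterma parameters are not covered. For them we add the following complement to \cite{WZ1}. It relies on the computations of that paper and needs no new ones.

\begin{thm}\label{thm:oterma}
For $\mu=0.0009537$, $C=3.03$ there are transversal heteroclinic orbits between $L_1^*$ and $L_2^*$, in both directions, in the Jupiter region. There are also transversal homoclinic orbits to $L_1^*$ in the interior region and to $L_2^*$ in the exterior region.
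\end{thm}

The paper is arranged as follows. Section~\ref{sec:prop} introduces scalings and the regularization. Section~\ref{sec:shadow} contains the shadowing tool, and Section~\ref{sec:arcs} the collision arcs to which it is applied. In Section~\ref{sec:half} we study solutions of Hill's problem in a half-plane, and in Section~\ref{sec:lyap} we continue the Lyapunov families. Theorems~\ref{thm:het} and~\ref{thm:symb} are proved in Section~\ref{sec:conn}, and Theorem~\ref{thm:oterma} in Section~\ref{sec:oterma}.

Some of the ingredients are known. Shadowing of collision arcs is due to Bolotin and MacKay \cite{BM1,BM2}. The arcs themselves go back to H\'enon \cite{H1}, who also found numerically that the Lyapunov families of Hill's problem tend to two of them \cite{H2}. Second species families of Hill's problem were constructed by Perko \cite{P}. The main new step is a proof that the families born at $L_1$ and $L_2$ reach these second species orbits. This cannot be done by perturbation, since Hill's problem has no small parameter along the way. We use instead two monotone functions, $\Phi$ and $\Psi$ in (\ref{eq:mono}), which prevent the orbits from touching the $x$-axis tangentially and from colliding.

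\section{Properties of PCR3BP: scalings and regularization}\label{sec:prop}

Write the position as $1-\mu+Vq$, where $V>0$ and $q\in\mathbb C$. Then (\ref{eq:pcr}) on the level $C=3(1-\mu)+V^2\Gamma$ becomes
\begin{equation}\label{eq:scaled}
\ddot q+2i\dot q=\nabla U(q)-\varepsilon\frac{q}{|q|^3},\qquad
|\dot q|^2=2U(q)+\frac{2\varepsilon}{|q|}-\Gamma ,
\end{equation}
where $\varepsilon=\mu/V^3$ and
\[
U(q)=\frac{|q|^2}2+\frac{1-\mu}{V^2}\Big(\frac1{|1+Vq|}-1+V\,{\rm Re}\,q\Big).
\]
The function $U$ is analytic in $(q,V,\mu)$, also at $V=0$, and $U(0)=0$. For $V=\mu=0$ we have $U=\frac32({\rm Re}\,q)^2$, which is {\em Hill's problem}. We use two choices of $V$:
\begin{itemize}
\item the {\em outer scaling} $V^2=3(1-\mu)-C$, in which $\Gamma=-1$;
\item the {\em Hill scaling} $V=\mu^{1/3}$, in which $\varepsilon=1$.
\end{itemize}
The system has the reversing symmetry $R:(q,t)\mapsto(\bar q,-t)$. Hence a solution that meets the $x$-axis perpendicularly twice is periodic.

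The Levi-Civita variables are $q=z^2$, $\zeta=2\bar z(\dot q+iq)$, $dt=2|z|^2d\sigma$, with $(z,\zeta)$ and $(-z,-\zeta)$ identified. They turn (\ref{eq:scaled}) into the flow on the level $\mathcal H=2\varepsilon$ of the analytic Hamiltonian
\[
\mathcal H=\tfrac14\big|\zeta-2i|z|^2z\big|^2+|z|^2\big(\Gamma-2U(z^2)\big).
\]

\begin{rem}\label{rem:close}
For $\varepsilon>0$ a collision solution passes through $z=0$ with $dz/d\sigma\ne0$. Consider a nearby collision-free solution on a short interval of $\sigma$ around this moment. We call this a {\em close passage}. On it $|q|$ has exactly one critical point, where $z$ is orthogonal to $dz/d\sigma$. The angle $\arg q$ varies by nearly $\pi$ on each side of this point. So a complete close passage cannot lie in a half-plane bounded by the $x$-axis.
\end{rem}

\section{Shadowing tools}\label{sec:shadow}

In this section $\Gamma=-1$, and $\varepsilon$ is independent of the parameter $p=(V,\mu)$ of $U$.

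\begin{defn}
A {\em collision arc} is a solution of (\ref{eq:scaled}) with $\varepsilon=0$ that starts and ends at $q=0$ and avoids $0$ in between. Vary its initial direction, and record where the solution meets a curve through $0$ transversal to the end of the arc. The arc is {\em nondegenerate} if this point moves with nonzero speed.
\end{defn}

Nondegenerate arcs persist under small changes of $p$. Let $D=\{|q|\le4\rho^2\}$. An orbit {\em $\delta$-follows} a sequence of arcs if it consists of passages through $D$ alternating with pieces that are $\delta$-close, in position and velocity, to the parts of the successive arcs outside $D$.

The next proposition is essentially the theorem of Bolotin and MacKay \cite{BM1,BM2}; compare also \cite{TS}. We prove it because we need uniformity in $p$, uniqueness in a fixed neighborhood, and head-on passages.

\begin{prop}\label{prop:shadow}
Let $\gamma_1,\dots,\gamma_m$ be nondegenerate collision arcs that depend continuously on $p$ in a compact set. Assume that their initial velocities are distinct, and that no initial velocity equals a final velocity. Then for every small $\rho$ there are $\delta,\varepsilon_0>0$ such that for all $p$ and $0<\varepsilon\le\varepsilon_0$ the following holds.
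\begin{enumerate}
\item Each bi-infinite sequence of these arcs is $\delta$-followed by exactly one orbit. This orbit is continuous in the sequence, in $p$ and in $\varepsilon$, and it tends to the chain of arcs as $\varepsilon\to0$.
\item These orbits form a hyperbolic set, on which a Poincar\'e map is conjugate to the full shift.
\item If the final velocity of $\gamma_j$ is never opposite to the initial velocity of $\gamma_{j'}$, then for small $\varepsilon$ the passages from $\gamma_j$ to $\gamma_{j'}$ are collision-free.
\end{enumerate}
\end{prop}

\pf All estimates are uniform in $p$. Put $z=s+v$, $\zeta=2(v-s)$ and $\omega=(s,v)\in\mathbb C^2$. Then $\mathcal H=-4\langle s,v\rangle+O(|\omega|^4)$, where $\langle\cdot,\cdot\rangle$ is the real scalar product. The equations are
\[
\omega'=(-s,v)+g(\omega),\qquad g=O(|\omega|^3).
\]
For small $\varepsilon$, the part of the level $\mathcal H=2\varepsilon$ over $D$ lies in the polydisc $|s|,|v|\le3\rho$.

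{\bf Step 1. Passage near the saddle.} Let $\omega^s(\sigma)$, $\sigma\ge0$, be the solution on the stable manifold of $0$ with $s(0)=\rho e^{i\alpha}$. Let $\omega^u(\sigma)$, $\sigma\le0$, be the solution on the unstable manifold with $v(0)=\rho e^{i\beta}$. Then
\[
\omega^s=e^{-\sigma}(s_\infty(\alpha),0)+O(e^{-2\sigma}),\qquad
\omega^u=e^{\sigma}(0,v_\infty(\beta))+O(e^{2\sigma}),
\]
together with the first derivatives.

Consider the boundary value problem $s(-T)=\rho e^{i\alpha}$, $v(T)=\rho e^{i\beta}$ in the polydisc. The Green operator of its linear part has norm at most $1$ in the supremum norm, and $g$ has a small Lipschitz constant. So the problem has a unique solution. Write this solution as
\[
\omega(\sigma)=\omega^s(\sigma+T)+\omega^u(\sigma-T)+\chi(\sigma).
\]
The boundary data for $\chi$ are $O(e^{-2T})$. So is the source term, because $|g(a+b)-g(a)-g(b)|\le{\rm const}\,|a||b|$. Hence $\chi=O(e^{-2T})$. Differentiating the integral equation gives the same bound for the first derivatives of $\chi$ in $\sigma,\alpha,\beta,T$. Evaluating $\mathcal H$ at $\sigma=0$ we get, with first derivatives,
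\begin{equation}\label{eq:energy}
\mathcal H=e^{-2T}\big(-4\langle s_\infty,v_\infty\rangle+O(e^{-T})\big).
\end{equation}

The solution $\omega^s$ arrives at $q=0$ with velocity $-s_\infty^2/|s_\infty|^2$, and $\omega^u$ departs with velocity $v_\infty^2/|v_\infty|^2$. Thus $\langle s_\infty,v_\infty\rangle=0$ exactly when these velocities are equal. By assumption this does not happen near the ends of our arcs. So for exactly one of the two lifts $\beta,\beta+\pi$ the equation $\mathcal H=2\varepsilon$ has a large solution $T$. This solution is unique, it has bounded derivatives in $\alpha,\beta$, and $e^{-2T}$ is of order $\varepsilon$.

On the level $\mathcal H=2\varepsilon$ take coordinates $(\alpha,\hat\alpha)$ on the section $|s|=\rho$ and $(\beta,\hat\beta)$ on the section $|v|=\rho$. Choose them smooth in $\varepsilon$, and so that for $\varepsilon=0$ the stable and unstable manifolds are $\hat\alpha=0$ and $\hat\beta=0$. We have shown that the passage is described by
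\[
\hat\alpha=A(\alpha,\beta),\qquad \hat\beta=B(\alpha,\beta),\qquad \|A\|_{C^1}+\|B\|_{C^1}=O(\varepsilon).
\]

{\bf Step 2. Chains.} The flow along $\gamma_j$ defines a map $(\beta,\hat\beta)\mapsto(\alpha,\hat\alpha)$. Nondegeneracy means that $\partial\hat\alpha/\partial\beta\neq0$. So near the arc this map can be written as $(\beta,\alpha)=G_j(\hat\beta,\hat\alpha)$, where $G_j$ has bounded derivatives. The orbits following a sequence $(j_n)$ are the solutions of
\[
(\beta_n,\alpha_n)=G_{j_n}\big(B(\alpha_{n-1},\beta_n),A(\alpha_n,\beta_{n+1})\big),\qquad n\in\mathbb Z .
\]
The right side is a contraction with constant $O(\varepsilon)$ on a fixed ball of $\ell^\infty$. This proves the first assertion and the conjugacy.

The linearized equation is also a contraction, so no nonzero tangent vector has a bounded orbit. A compact chain recurrent invariant set with this property is hyperbolic \cite{CFS}. This gives the second assertion.

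If the two velocities are not opposite, then $s_\infty$ and $v_\infty$ are linearly independent. For bounded $\sigma$ we have $e^Tz\to s_\infty e^{-\sigma}+v_\infty e^\sigma\neq0$. For large $|\sigma|$ one of $\omega^s,\omega^u$ dominates. Hence $z\ne0$. \qed

\section{The collision arcs}\label{sec:arcs}

Here $\mu=0$. Let $C_J=3-e_J^2\approx2.919$, where $e_J$ is the root in $(0,1)$ of
\begin{equation}\label{eq:CJ}
\pi+\arccos e-e\sqrt{1-e^2}=\tfrac{3\pi}2(1-e^2)^{3/2}.
\end{equation}
This root is unique. Indeed, the difference of the two sides is $0$ at $e=0$, is $\pi$ at $e=1$, and has derivative $\sqrt{1-e^2}\,(9\pi e/2-2)$.

\begin{lem}\label{lem:arcs}
For $C\in(C_S,3]$, in the outer scaling, there are nondegenerate collision arcs $\gamma_1,\gamma_2$ that are continuous in $C$ and avoid the Sun. The value $C=3$ corresponds to $V=0$. On each compact subinterval of $(C_S,3)$ there are two more such arcs $\gamma_S,\gamma_X$, which make the turns described in Theorem~\ref{thm:symb}. These arcs satisfy the assumptions of Proposition~\ref{prop:shadow}. In the transitions (\ref{eq:graph}), opposite velocities occur only for $\gamma_2\to\gamma_2$ at $C=C_J$.
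\end{lem}

\pf {\bf Step 1. Kepler ellipses.} Let $1<C<3$, and work in the unscaled variables. Consider a Kepler ellipse with angular momentum $h>0$, semi-major axis $a$ and eccentricity $e$. Its Jacobi constant is $C=1/a+2h$. It crosses the unit circle with radial velocity $\pm w$ and relative tangential velocity $h-1$, where $w^2+(h-1)^2=V^2=3-C$. For fixed $C$, the number $h$ is a regular coordinate for the initial direction on the interval
\[
\max(0,1-V)<h<\min(1+V,C/2).
\]
The value $a=1$ corresponds to $h_0=(C-1)/2$, and $a$ increases with $h$.

Let $f,E,M\in(0,\pi)$ be the true, eccentric and mean anomalies of the outward crossing. Then $f>M$, $M=E-e\sin E$, and
\[
e\cos f=h^2-1,\quad e\sin f=hw,\quad e\cos E=1-1/a,\quad e\sin E=w/\sqrt a .
\]
The longitude in the rotating frame advances by $2P$ during a passage inside the unit circle and by $2Q$ during a passage outside it, where
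\[
P=f-a^{3/2}M,\qquad Q=\pi-f-a^{3/2}(\pi-M),\qquad P+Q=\pi(1-a^{3/2}).
\]
Differentiate in $h$, using $a'=2a^2$, $w'=(1-h)/w$ and $e^2=1-h^2/a$. This gives
\[
e^2f'=h(h^2-1)w'-(h^2+1)w,\qquad e^2a^{3/2}M'=(h^2-1)w'-a(h^2+1)w .
\]
Therefore $P'=-3a^{5/2}M+N_1+N_2$ and $(P+Q)'=-3\pi a^{5/2}$, where
\[
N_1=(h^2+1)a^{3/2}\sin E\cos E,\qquad N_2=\frac{(1-h)^3(1+h)}{we^2}.
\]
A sequence of alternating passages ends at Jupiter if its total advance lies in $2\pi\mathbb Z$. The resulting arc is nondegenerate if the $h$-derivative of this advance is not zero.

{\bf Step 2. The arc $\gamma_2$} consists of the passages inside, outside, inside, with $2P+Q=0$. This equation says that $\pi+f=a^{3/2}(\pi+M)$, so it forces $1<a^{3/2}<2$.

Let $a>1$. Since $h^2\le a$, we have $N_1\le a^{5/2}$. If $h\ge1$, then $N_2\le0$. If $h<1$, then both $w^2$ and $e^2$ exceed $1-h^2$, so $N_2<1$. Thus
\[
(2P+Q)'=-3a^{5/2}(\pi+M)+N_1+N_2<0\qquad\mbox{for } h>h_0 .
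\]
At $h_0$ we have $2P+Q=f-M>0$. At the right end of the interval either $a\to\infty$, or $f,M\to0$ with $a>1$. In both cases $2P+Q$ becomes negative. So there is a unique zero $h_2$, and it is simple. At the two intermediate crossings the advance is $\pm2P=\pm2\pi(a^{3/2}-1)\notin2\pi\mathbb Z$, so there is no early collision.

For $h=1$ we have $f=\pi/2$, $e=V$, $a=1/(1-e^2)$ and $\cos E=e$. The equation $2P+Q=0$ then becomes (\ref{eq:CJ}). Hence $h_2=1$ exactly when $C=C_J$.

{\bf Step 3. The arc $\gamma_1$} consists of the passages outside, inside, outside, with $P+2Q=0$. This forces $a<1$. For $a<1$ we have $h<1$, $N_2>0$, $|N_1|\le a^{3/2}$ and $a>1/2$. Hence
\[
(P+2Q)'=-3a^{5/2}(2\pi-M)-N_1-N_2<0\qquad\mbox{for } h<h_0 .
\]
At $h_0$ the value is $M-f<0$. At the left end $f\to\pi$. If $C>2$, then also $M\to\pi$, and $P+2Q\to\pi(1-a^{3/2})>0$. If $C\le2$, then $h\to0$, $a\to1/C$, $\cos E\to1-C$, and
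\[
C^{3/2}(P+2Q)\to\pi C^{3/2}+M-2\pi .
\]
This limit increases with $C$ and vanishes at $C_S$, by (\ref{eq:CS}). So for $C>C_S$ there is a unique zero $h_1$, it is simple, and $h_1\to0$ as $C\downarrow C_S$. The intermediate advances are $\pm2\pi(1-a^{3/2})\notin2\pi\mathbb Z$.

{\bf Step 4. The arcs $\gamma_S$ and $\gamma_X$.} Fix a large $n$. The arc $\gamma_S$ has $n+1$ inside and $n$ outside passages, and $\gamma_X$ has $n$ inside and $n+1$ outside passages. They are defined by
\[
P+n(P+Q)=\pi,\qquad Q+n(P+Q)=-\pi,
\]
respectively. At $h_0$ we have $P+Q=0$, $(P+Q)'=-3\pi$ and $0<P=-Q<\pi$. By the implicit function theorem there are simple roots $h_S<h_0<h_X$. They tend to $h_0$ as $n\to\infty$, locally uniformly in $C$. On $\gamma_S$ both $P$ and $P+Q$ are positive, so all intermediate advances lie in $(0,2\pi)$. On $\gamma_X$ both $Q$ and $P+Q$ are negative, so they lie in $(-2\pi,0)$.

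The arcs $\gamma_2,\gamma_S$ depart with velocity $(-w,h-1)$ and arrive with velocity $(w,h-1)$. For $\gamma_1,\gamma_X$ the sign of $w$ is reversed. For large $n$ we have $h_1<h_S<h_X<h_2$ and $h_X<1$. This gives the assumptions of Proposition~\ref{prop:shadow}. In a transition of (\ref{eq:graph}) between different arcs the radial velocity keeps its sign. In a transition from an arc to itself the velocities are opposite only if $h=1$.

{\bf Step 5. The case $V=0$.} Write $q=x+iy$. Up to translations in $t$ and $y$, the solutions are
\begin{equation}\label{eq:free}
x=2u+e\cos t,\qquad y=-3ut-2e\sin t .
\end{equation}
Start at the origin with velocity $(-w,u)$, where $u,w>0$ and $u^2+w^2=1$. Then $e^2=4u^2+w^2$, and the starting time is $-\tau$, where $\tau=\pi+\arctan(w/2u)$. The third return to $x=0$ is at time $\tau$, at height $2(2w-3u\tau)$. This height vanishes exactly when
\begin{equation}\label{eq:tan}
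\tan\tau=3\tau/4 ,
\end{equation}
an equation with one root in $(\pi,3\pi/2)$. Moreover,
\[
\frac{d}{du}(2w-3u\tau)=-3\tau+\frac{4uw^2-2u^3}{we^2}\le-3\tau+1<0 .
\]
At the two intermediate crossings $|y|=3u(2\pi-\tau)+2w\ne0$. So we obtain a nondegenerate arc $\gamma_2$, with final velocity $(w,u)$. We put $\gamma_1=-\gamma_2$. The conditions on the velocities clearly hold.

For small $V>0$ these two arcs continue to Kepler arcs with the same patterns of passages and with total advance $0$. By the uniqueness in Steps 2 and 3, they are the arcs found there. \qed

\section{Solutions of Hill's problem in a half-plane}\label{sec:half}

From now on $q=x+iy=re^{i\theta}$. Hill's equations are
\[
\ddot x=2\dot y+(3-k)x,\qquad \ddot y=-2\dot x-ky,\qquad k=\varepsilon/r^3 ,
\]
with $\Gamma=3x^2+2\varepsilon/r-\dot x^2-\dot y^2$. Besides $R$ they have the reversing symmetry $R':(x,y,t)\mapsto(-x,y,-t)$. Multiplying lengths by $\lambda$ multiplies $\varepsilon$ by $\lambda^3$ and $\Gamma$ by $\lambda^2$. Unless stated otherwise, $\varepsilon=1$. The equilibria are then $L_1=(-d,0)$ and $L_2=(d,0)$, where $3d^3=1$. Note that $k>3$ exactly when $r<d$.

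At both equilibria the real eigenvalues $\pm\lambda$ satisfy $\lambda^2=1+2\sqrt7<9$. So the unstable direction has slope $(\lambda^2-9)/2\lambda<0$.

Define
\[
u=\dot y+2x,\qquad m=x\dot y-y\dot x,\qquad \ell=m+r^2,
\]
\[
\Phi=\ell-\tfrac34y^2,\qquad \Psi=\Phi-\tfrac14u^2 .
\]
Direct differentiation gives, for any $\varepsilon$,
\begin{equation}\label{eq:mono}
\dot u=-ky,\qquad \dot\ell=-3xy,\qquad \dot\Phi=-\tfrac32uy,\qquad \dot\Psi=\tfrac12(k-3)uy .
\end{equation}
On the $x$-axis we have
\begin{equation}\label{eq:axis}
\Phi=x(u-x),\qquad \Psi=-\tfrac14\dot y^2 .
\end{equation}

\subsection{Tangencies with the axis}

\begin{lem}\label{lem:trap}
Let $y\ge0$ on $(t_0,t_1]$. Assume that $u\le0$ and $\Phi\ge0$ at $t_0$, possibly in the sense of limits. Then $q(t_1)$ is not on the positive $x$-axis.
\end{lem}

\pf By (\ref{eq:mono}) both inequalities persist. By (\ref{eq:axis}) they are incompatible on the positive axis. \qed

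We say that a nonconstant solution {\em lifts off at $x_0$} at time $t_0$ if $x=x_0$, $y=\dot y=0$ and $\dot x\le0$ at that time. The last condition follows from the others if $y\ge0$ after $t_0$, because $\ddot y=-2\dot x$ there. We also allow $t_0=-\infty$, $x_0=\pm d$. This means that the solution is the unstable branch of the equilibrium that enters $y>0$. In every case $u=2x_0$, $\Phi=\ell=x_0^2$ and $\Psi=0$ at $t_0$.

\begin{lem}\label{lem:fall}
If a solution lifts off at $x_0\le d$ and $y\ge0$ on $(t_0,t_1]$, then $q(t_1)$ is not on the positive $x$-axis.
\end{lem}

\pf For $x_0<0$ this is Lemma~\ref{lem:trap}. Let $0<x_0\le d$, and suppose that $q(t_1)$ is on the positive axis. Just after $t_0$ we have $r<x_0$. For finite $t_0$ this is because either $\dot r<0$, or $\dot r=0$ and $\ddot r=(3-k)x_0<0$. For $t_0=-\infty$ it follows from the slope of the unstable direction.

Let $t_2$ be the first time after $t_0$ at which $u=0$, or $r=d$, or $t=t_1$. By (\ref{eq:mono}), $\Psi>0$ on $(t_0,t_2]$. So $y>0$ there, by (\ref{eq:axis}), and $t_2<t_1$. If $u(t_2)=0$, then $\Phi(t_2)>0$, which contradicts Lemma~\ref{lem:trap}. Hence $r(t_2)=d$, and $r$ has a local minimum at some $t_3\in(t_0,t_2)$.

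As long as $x\ge0$ we have $m\le\ell\le d^2$, and so $(\cos\theta)^{\textstyle\cdot}=m\dot u\ge d^2\dot u$. Integration gives
\begin{equation}\label{eq:cos}
\cos\theta\ge1+d^2(u-2x_0)\ge\tfrac13+d^2u .
\end{equation}
Therefore $x$ stays positive, and (\ref{eq:cos}) holds on all of $(t_0,t_2)$.

At $t_3$ we have $\ell\ge\Psi>0$ and
\[
0\le\ddot r=\frac{\ell^2}{r^3}-r+\frac{3x^2}r-\frac1{r^2}\le\frac{\ell^2}{r^3}+2r-\frac1{r^2}.
\]
Put $r=d\nu$, where $0<\nu<1$. Then
\[
\Big(\frac{\ell}{rd}\Big)^2\ge\frac3\nu-2\nu^2=(2-\nu)^2+\frac{(1-\nu)(3-\nu+3\nu^2)}\nu\ge(2-\nu)^2 ,
\]
so $\ell/r+r\ge2d$. Since $\dot r=0$, we get $u=(\ell/r+r)\cos\theta\ge2d\cos\theta$. Now (\ref{eq:cos}) gives $\cos\theta\ge\frac13+\frac23\cos\theta$. This contradicts $y(t_3)>0$. \qed

\begin{lem}\label{lem:escape}
If a solution lifts off at $x_0\le-d$, then $y>0$ and $r>d$ for all $t>t_0$.
\end{lem}

\pf Both inequalities hold just after $t_0$. (If $t_0$ is finite and $\dot x(t_0)=0$, use $\dddot y=-2\ddot x>0$.) Suppose that one of them first fails at $t_*$. On $(t_0,t_*)$ we have $u<2x_0$ and $k<3$, so $\Psi(t_*)>0$. Hence $y(t_*)>0$ and $r(t_*)=d$.

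Let $c=-\dot x(t_0)\ge0$. The function $3x^2+2/|x|$ is smallest at $|x|=d$. So conservation of $\Gamma$ gives $|\dot q(t_*)|^2\le c^2-3y(t_*)^2$. In particular $c>0$, so $t_0$ is finite, say $t_0=0$. Moreover,
\begin{equation}\label{eq:ellup}
\ell(t_*)\le d^2+dc .
\end{equation}

Put $X=x_0-x$. On $(0,t_*]$ we have
\[
\ddot X+X=x_0-2u+kx>3|x_0|-d^{-2}\ge0 .
\]
Hence $X>c\sin t$ for $0<t\le\min(\pi,t_*)$. There $r\ge|x|>d$, so $t_*>\pi$.

Let $J=\int_0^\pi y\,dt$. On $[0,\pi]$ we have $\dot y=2X-\int_0^tky\ge2c\sin t-3J$. If $3J\le c$, then two integrations give $J\ge c(2\pi-\pi^2/2)>c/3$, which is absurd. So $3J>c$, and by (\ref{eq:mono})
\[
\ell(t_*)\ge\Phi(t_*)\ge d^2+3dJ>d^2+dc .
\]
This contradicts (\ref{eq:ellup}). \qed

\begin{lem}\label{lem:transv}
Let a nonconstant solution satisfy $y\ge0$ on a compact interval, and let $x>0$, $y=\dot x=0$ at both ends. Then $y$ and $\dot y$ never vanish together on this interval.
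\end{lem}

\pf Suppose that they vanish at a point with abscissa $x_0$. If it is an interior point, then $\dot x\le0$ there. At an endpoint $\dddot y=2(k-3)x_0$, so $x_0\le d$ at the left end and $x_0\ge d$ at the right end. The case $x_0\le d$, at a point other than the right end, contradicts Lemma~\ref{lem:fall}. In the remaining case $x_0\ge d$ and the point is not the left end. Then Lemma~\ref{lem:escape} and the symmetry $R'$ give $y>0$ at all earlier times, a contradiction. \qed

\subsection{A criterion for no return}

Let $\varepsilon\ge0$ be arbitrary and put $Y=y-2\dot x$. Then
\begin{equation}\label{eq:guid}
\dot Y=-3u+2kx,\qquad \dot x^2+(x-2u)^2=3u^2+2\varepsilon/r-\Gamma .
\end{equation}
For $\rho>0$ let $e_\rho(u)=(3u^2+2\varepsilon/\rho+|\Gamma|)^{1/2}$, and consider the open condition
\begin{equation}\label{eq:E}
y>\rho,\qquad u>2\varepsilon/\rho^2,\qquad Y-2e_\rho(u)>\rho .
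\end{equation}

\begin{lem}\label{lem:noreturn}
\begin{enumerate}
\item If (\ref{eq:E}) holds at some time, then it holds at all earlier times.
\item Let $\varepsilon=1$ and $y\ge0$ on $(-\infty,0]$. Then either the solution tends to $L_1$ or $L_2$ as $t\to-\infty$, or (\ref{eq:E}) holds at some time for some $\rho$.
\end{enumerate}
\end{lem}

\pf 1. Go backward in time. As long as $y>\rho$, the function $u$ increases at a rate at most $\varepsilon/\rho^2$. The function $Y$ increases at a rate at least $3u-2\varepsilon/\rho^2$. Since $|e_\rho'|\le\sqrt3$ and $6>2+2\sqrt3$, the function $Y-2e_\rho(u)$ increases. Finally $y\ge Y-2e_\rho(u)$, by (\ref{eq:guid}).

2. By Remark~\ref{rem:close}, $r\ge\rho_0$ for some $\rho_0>0$. Backward in time $u$ increases, at most linearly. If it is unbounded, then $Y$ grows faster than linearly, and (\ref{eq:E}) eventually holds with $\rho=\rho_0$.

If $u$ is bounded, then so are $x$ and $\dot x$. Suppose first that $y$ is unbounded. Then $\Phi=y^2/4-y\dot x+x(u-x)$ is unbounded above. By (\ref{eq:mono}), $u$ is positive at some time, and hence it stays above a positive constant at all earlier times. Choosing first $\rho$ large and then a time with $y$ large, we get (\ref{eq:E}).

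If $y$ is bounded, then $u$ is constant on the $\alpha$-limit set. So $y\equiv0$ there, and this set is an equilibrium. \qed

\section{The Lyapunov orbits}\label{sec:lyap}

\begin{defn}
A {\em Lyapunov arc} is a solution of Hill's problem on $[-\tau,0]$ with $y>0$ in the interior, and with $x>0$, $y=\dot x=0$ at both ends. Its {\em data} are $\xi=x(0)$ and $b=-\dot y(0)$. The set of the data of all Lyapunov arcs is denoted by $Z$.
\end{defn}

A Lyapunov arc and its image under $R$ form a periodic orbit. By Lemma~\ref{lem:transv} the arc meets the axis transversally, so $b>0$. By Lemma~\ref{lem:noreturn} it never satisfies (\ref{eq:E}). Note also that $\dot r=0$ at both of its ends.

\subsection{A priori bounds}

\begin{lem}\label{lem:bounds}
On $Z$ we have $b<50\,\xi$, and $\xi$ is bounded away from $0$.
\end{lem}

\pf Use the time $s=-t$, denote $d/ds$ by a prime, and put $J(s)=\int_0^sx$. As long as $x\ge0$ we have $(x'+2y)'=(3-k)x\le3x$. So $x'+2y\le3J$. In particular $J''\le3J$, and $J\le\xi\sinh(\sqrt3s)/\sqrt3$. Also
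\[
(\ell+\tfrac34x^2)'=\tfrac32x(x'+2y)\le\tfrac92JJ' .
\]
Since $\ell(0)=\xi^2-\xi b$, for $s\le\pi/2$ this yields
\[
\ell\le\tfrac74\xi^2-\xi b+\tfrac34\xi^2\sinh^2(\sqrt3\pi/2)<\xi(50\,\xi-b).
\]
Suppose that $b\ge50\,\xi$. Then $\theta'=1-\ell/r^2>1$, so $\theta$ reaches $\pi/2$ before $s=\pi/2$, with $\ell<0$. After that $\ell'=3xy\le0$, and $\theta$ keeps increasing. So the arc cannot return to the positive axis.

Now suppose that $\xi_n\to0$. Divide lengths by $\xi_n$ and time by $\xi_n^{3/2}$. Since $b_n\to0$, in Levi-Civita variables the solutions converge to the Keplerian fall from rest at $(1,0)$. For this solution $z$ is real. The function $|z|^2$ has nondegenerate critical points at the start and at the collision, and none in between. So for large $n$ the last critical point of $r$ before $t=0$ belongs to a close passage. There $z$ is nearly imaginary, that is, $x<0$. The arc does not start at this point, so it contains the whole close passage. This contradicts Remark~\ref{rem:close}. \qed

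\begin{lem}\label{lem:compact}
Let $(\xi_n,b_n)\in Z$ converge to $(\xi,b)$. If $(\xi,b)\ne(d,0)$, then $(\xi,b)\in Z$. If $(\xi,b)=(d,0)$, then the arcs converge uniformly to $L_2$ in phase space.
\end{lem}

\pf Let $(\xi,b)\neq(d,0)$. We may assume that $\tau_n\to\tau\in[0,\infty]$. If $\tau=0$, then Rolle's theorem gives $\dot y(0)=\ddot x(0)=0$ for the limit solution, so it is the equilibrium. Hence $\tau>0$. The limit solution has $y\ge0$ on $[-\tau,0]$, as far as it is defined.

Suppose that, followed backward, it has a collision at a time $t_0\ge-\tau$. By Remark~\ref{rem:close} the arcs must start at the critical point of $r$ in the close passage. There $z$ is real, so the limit solution is ejected along the negative $x$-axis. As $t\downarrow t_0$ we have $r\sim{\rm const}\,(t-t_0)^{2/3}$, $\dot r=O((t-t_0)^{-1/3})$ and $\ell\to0$. By (\ref{eq:mono}), $\ell=o(r^2)$, and so $\dot\theta\to-1$. Hence $\dot y=\dot r\sin\theta+r\dot\theta\cos\theta\to0$, and $u,\Phi\to0$. This contradicts Lemma~\ref{lem:trap} with $t_1=0$. So there is no collision.

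If $\tau<\infty$, the limit is a Lyapunov arc, by Lemma~\ref{lem:transv}. If $\tau=\infty$, apply Lemma~\ref{lem:noreturn}. Condition (\ref{eq:E}) is open, so it cannot hold for the limit. Convergence to an equilibrium is excluded by Lemma~\ref{lem:fall} with $t_0=-\infty$. This proves the first assertion.

Let $(\xi,b)=(d,0)$, and suppose that the arcs leave a small ball around $L_2$ in phase space. The last time $t_n$ at which the $n$th arc is on the boundary of this ball tends to $-\infty$. After a time shift by $t_n$, a subsequence converges to a nonconstant solution that stays in the ball with $y\ge0$ for $t\ge0$. As in Lemma~\ref{lem:noreturn}, it tends to $L_2$ as $t\to+\infty$. By Lemma~\ref{lem:escape} and the symmetry $R'$, it has $y>0$ and $r>d$ at all times. So the shifted starting times of the arcs tend to $-\infty$. Backward in time $u$ increases from $2d$, so the limit solution does not tend to an equilibrium. Hence it satisfies (\ref{eq:E}) at some time, and so do the arcs for large $n$. This is impossible. \qed

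\subsection{Large Lyapunov arcs}

Let $\gamma_2$ be the collision arc of Lemma~\ref{lem:arcs} for $V=\mu=0$.

\begin{lem}\label{lem:large}
Let $(\xi_n,b_n)\in Z$ and $\xi_n\to\infty$. Then $b_n\to\infty$ and $\Gamma_n\to-\infty$. Rescale the corresponding periodic orbits to $\Gamma=-1$. Then for every small $\rho$ and every $\delta>0$ they $\delta$-follow the constant sequence $\gamma_2$ for all large $n$.
\end{lem}

\pf Divide lengths by $\xi_n$, so that $\varepsilon_n=\xi_n^{-3}\to0$. By Lemma~\ref{lem:bounds} we may pass to a subsequence whose data converge and for which $\tau_n\to\tau\in[0,\infty]$. As before, $\tau>0$. By (\ref{eq:free}), in the time $s=-t$ the limit solution is
\[
x=2u+e\cos s,\qquad y=3us+2e\sin s,\qquad 2u+e=1 ,
\]
with $u$ constant. Convergence holds up to the first time $s_*\in(0,\infty]$ at which it reaches the origin.

If $\tau<s_*$, then $x>0$ and $\dot y\ge0$ at $s=\tau$, so $u>0$. But $\dot x=y=0$ there, which gives $3u\tau=0$, a contradiction. If $\tau=s_*=\infty$, then $y\ge0$ for all $s\ge0$. This forces $u>0$. Then (\ref{eq:E}) holds for large $s$, which is again impossible. So $s_*<\infty$ and $s_*\le\tau$.

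Since $y\ge0$ on $[0,s_*]$, we have $u=\dot y\ge0$ at the origin. The equations $2u=-e\cos s_*$ and $3us_*=-2e\sin s_*$ exclude $u=0$. So $u>0$, and $s_*$ solves (\ref{eq:tan}). If $s_*>2\pi$, then $y(s_*-2\pi)=-6\pi u<0$, which is impossible. Hence $s_*$ is the only root of (\ref{eq:tan}) in $(0,2\pi]$, which lies in $(\pi,3\pi/2)$. Thus the limit is a multiple of the first half of $\gamma_2$. In particular $b_n/\xi_n$ and $-\Gamma_n/\xi_n^2$ have positive limits.

It remains to show that the arcs begin in the passage near the origin that occurs at $s\approx s_*$. In a small disc $r\le\rho_1$, for large $n$,
\[
\tfrac12(r^2)^{\textstyle\cdot\cdot}=|\dot q|^2+2m+3x^2-\varepsilon_n/r\ge{\rm const}>0 .
\]
So the passage lasts a time $O(\rho_1)$ and contains only one critical point of $r$. By (\ref{eq:mono}), $\ell=O(\rho_1^3)+o(1)$ throughout the passage.

If the arc did not start at this critical point, it would contain the point where the solution enters the disc. There $\dot r\le0$, $y\ge0$ and $m=O(\rho_1^2)$. Hence $\dot y\le O(\rho_1)$ and $u\le O(\rho_1)$ at that point. But $u$ decreases along the arc, and its final value has a positive limit. For small $\rho_1$ this is a contradiction. \qed

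\subsection{Continuation from the libration points}

We use the classical description of a neighborhood of a collinear point \cite{M,Co}. The only orbits that stay in a small neighborhood of $L_2$ are $L_2$ itself and the orbits of the local family. These orbits are hyperbolic, symmetric and nearly elliptic. They are smoothly parametrized by $b$, and in the Hill scaling they depend smoothly on $\mu^{1/3}$.

\begin{prop}\label{prop:cont}
Let $\rho>0$ be small, and let $\delta,\varepsilon_0>0$. For all small $\mu>0$ and $i=1,2$, a path of collision-free symmetric periodic orbits joins the local family of $L_i$ to an orbit with the following properties. It has $3-C=O(\mu^{2/3})$, and in the outer scaling it has $\varepsilon<\varepsilon_0$ and $\delta$-follows the constant sequence $\gamma_i$.
\end{prop}

\pf Hill's problem is invariant under $q\mapsto-q$, so it is enough to treat $i=2$.

For $(\xi,b)$ near $Z$, follow the solution with these data backward to its previous crossing of the $x$-axis. Let $F(\xi,b)$ be the value of $\dot x$ there. By Lemma~\ref{lem:transv}, $F$ is well defined and analytic in a neighborhood of $Z$, and its zero set there is $Z$. By Lemmas~\ref{lem:bounds}--\ref{lem:large}, the set $Z\cap\{b_1\le b\le b_2\}$ is compact whenever $0<b_1<b_2$.

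By the same lemmas, the arcs with small $b$ are uniformly close to $L_2$. So for small $b_1$ the slice $Z\cap\{b=b_1\}$ is a single point, which belongs to the local family. At this point $\nabla F\ne0$. Otherwise the derivative of the half-turn map would preserve the line $\dot x=0$, and by reversibility the return map would have the eigenvalue $1$. Since $b$ parametrizes the local family, $\partial F/\partial\xi\neq0$ there.

Choose $b_2$ large. By Lemmas~\ref{lem:bounds} and~\ref{lem:large}, every orbit with $b=b_2$, rescaled to $\Gamma=-1$, has $\varepsilon<\varepsilon_0/2$ and $(\delta/2)$-follows $\gamma_2$.

Let $O$ be a small relatively open neighborhood of $Z\cap\{b_1\le b\le b_2\}$ in the strip $b_1\le b\le b_2$. Then $F\neq0$ on the relative boundary of $O$. Define $F_\mu$ in the same way as $F$, for the PCR3BP in the Hill scaling. It is analytic, and $F_\mu\to F$ in $C^1(\overline O)$ as $\mu\to0$. So for small $\mu$ the function $F_\mu$ has no zero on the relative boundary of $O$. On the slice $b=b_1$ it has exactly one zero. This zero is simple, and it belongs to the local family of $L_2$ for this $\mu$.

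The degree of $F_\mu(\cdot,b_1)$ is therefore $\pm1$. By the Leray--Schauder continuation principle, a connected set of zeros of $F_\mu$ joins $b=b_1$ to $b=b_2$. The zero set of an analytic function is locally path connected, so some path of zeros does the same. Each zero gives a symmetric periodic orbit. As $\mu\to0$, the zeros with $b=b_2$ approach $Z\cap\{b=b_2\}$, so the last orbit of the path has the stated properties. \qed

\section{Homo- and heteroclinic connections and symbolic dynamics}\label{sec:conn}

\noindent{\bf Proof of Theorem~\ref{thm:het}:} By Lemma~\ref{lem:arcs} and the persistence of nondegenerate arcs, Proposition~\ref{prop:shadow} applies to $\gamma_1,\gamma_2$ for
\[
0\le V\le\sqrt{3-C_0},\qquad 0\le\mu\le\mu_0 ,
\]
if $\mu_0$ is small. Let $\rho,\delta,\varepsilon_0$ be the resulting constants. In the outer scaling $\varepsilon=\mu\,(3(1-\mu)-C)^{-3/2}$. For fixed $\mu$, the values $C\ge C_0$ with $0<\varepsilon\le\varepsilon_0$ form an interval. If $K$ is large, this interval contains $[C_0,3-K\mu^{2/3}]$.

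On this interval let $L_i^*(C)$ be the orbit following the constant sequence $\gamma_i$. It is periodic, hyperbolic and continuous in $C$. By the uniqueness in Proposition~\ref{prop:shadow}, the path of Proposition~\ref{prop:cont} ends at one of the orbits $L_i^*(C)$. This proves the first assertion.

The orbits following $\dots\gamma_1\gamma_1\gamma_2\gamma_2\dots$ and $\dots\gamma_2\gamma_2\gamma_1\gamma_1\dots$ are heteroclinic, by the continuity of the coding. They lie in a hyperbolic set, so they are transversal. \qed

\noindent{\bf Proof of Theorem~\ref{thm:symb}:} Apply Proposition~\ref{prop:shadow} to the four arcs of Lemma~\ref{lem:arcs}. On $I$ the number $V$ is bounded away from $0$, so $\varepsilon\to0$ uniformly as $\mu\to0$. By uniqueness, the constant sequences $\gamma_1,\gamma_2$ give the orbits of Theorem~\ref{thm:het}. The two homoclinic orbits follow $\dots\gamma_1\gamma_S\gamma_1\dots$ and $\dots\gamma_2\gamma_X\gamma_2\dots$. \qed

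The statement on collisions made after Theorem~\ref{thm:symb} follows from the last assertions of Proposition~\ref{prop:shadow} and Lemma~\ref{lem:arcs}.

\section{Transversality for the comet Oterma}\label{sec:oterma}

We say that two analytic arcs {\em cross} at an isolated common point if one of them passes there from one side of the other to the opposite side. It is a classical idea that such crossings produce transversal intersections \cite{CR,BW}. We need it in the following form.

\begin{lem}\label{lem:cross}
Let $P$ be an analytic local diffeomorphism of the plane with a saddle fixed point whose eigenvalues are positive. Let analytic arcs $\gamma$ and $\gamma'$ cross its stable and unstable manifold, respectively, away from the fixed point. Then $P^n(\gamma)$ meets $\gamma'$ transversally for all large $n$.
\end{lem}

\pf In suitable analytic coordinates $P(x,y)=(xA(x,y),yB(x,y))$, where $A(0)>1>B(0)>0$. After iterating the arcs and changing signs, we may assume that they cross the axes at $(0,y_0)$ and $(x_0,0)$, where $0<x_0,y_0<\rho$ and $\rho$ is small. Each arc has a half in the open first quadrant. We keep short pieces of these halves.

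In the coordinates $(\log x,\log y)$ we have $DP={\rm Id}+O(x+y)$. Along an orbit segment in $(0,\rho)^2$ the sum of the values of $x+y$ is $O(\rho)$. So $DP^n={\rm Id}+O(\rho)$ along such a segment, uniformly in $n$.

The contacts with the axes have finite order. Hence $d\log y/d\log x\to0$ at the end of $\gamma$, and $d\log x/d\log y\to0$ at the end of $\gamma'$. For large $n$ an initial piece of $P^n(\gamma)$ is therefore a graph of small slope over $\log x<\log\rho$, and on this graph $y\to0$ as $n\to\infty$. It meets the steep curve $\gamma'$, and it does so transversally. \qed

We use the following facts from \cite[Lemmas 5.5, 5.6, 6.2, 6.4, 6.6 and Section 7]{WZ1} and \cite[Section 5.2]{WZ2}. In the section $y=0$ there are parallelograms $H_1,H_2,F_0,E_0$. The symmetry $R$ maps each of them to itself, and exchanges its left and right edges with its top and bottom edges. The parallelogram $H_j$ contains the saddle fixed point $L_j^*$, which has positive eigenvalues. By the cone estimates on $H_j$, the points that stay in $H_j$ forever converge uniformly to $L_j^*$. For
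\[
(N,j)=(H_1,1),\ (H_1,2),\ (F_0,1),\ (E_0,2)
\]
there is a chain of covering relations from $N$ to $H_j$. The first two chains lie in the Jupiter region. The other two start in the interior and the exterior region, respectively. Let $\Sigma(N,j)$ be the compact set of points of $N$ that follow the chain and then stay in $H_j$. This set misses the left and right edges of $N$, and it meets every curve that joins them through the interior of $N$.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:oterma}:} The set $\Sigma(N,j)$ separates the left edge of $N$ from the right edge. So it has a connected subset joining the top and bottom edges. It also lies in a compact arc of the analytic curve $W^s(L_j^*)$. Hence it contains an arc $W(N,j)$ that joins the top and bottom edges through the interior of $N$ and avoids the corners. The arc $R(W(N,j))$ lies in $W^u(L_j^*)$ and joins the left and right edges.

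Consider two arcs $R(W(N,j))$ and $W(N,j')$. If they had infinitely many common points, they would coincide by analyticity. This is impossible, because their endpoints differ. So they have finitely many common points, and they cross at one of them.

For $N=H_1$ we get a crossing of $W^u(L_1^*)$ with $W^s(L_2^*)$. Its image under $R$ is a crossing of $W^u(L_2^*)$ with $W^s(L_1^*)$. For $N=F_0$ and $N=E_0$ we get an interior homoclinic crossing for $L_1^*$ and an exterior one for $L_2^*$.

Apply Lemma~\ref{lem:cross} with $\gamma\subset W^u$ and $\gamma'\subset W^s$ both taken at a homoclinic crossing. This gives a transversal homoclinic orbit that makes the same excursion twice. Applied at $L_2^*$ to the two heteroclinic crossings, the lemma gives a transversal homoclinic orbit to $L_1^*$ in the Jupiter region. Apply the lemma once more, at $L_1^*$, to this orbit and the crossing from $L_1^*$ to $L_2^*$. We obtain a transversal heteroclinic orbit in the Jupiter region. The symmetry $R$ gives one in the opposite direction. \qed

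\section{Concluding remarks, future work}

The statement one would like to have is Theorem~\ref{thm:het} on the whole interval $C_0\le C<C_2$. The missing part has length $O(\mu^{2/3})$ and is governed by Hill's problem with bounded $\Gamma$. The paths of Proposition~\ref{prop:cont} cross this part, so Lyapunov orbits exist at all these energies. However, we have not shown that they are unique or hyperbolic there, and we have not shown that $C$ is monotone along the paths. A linearized analogue of Lemmas~\ref{lem:fall} and~\ref{lem:escape}, in the form of an invariant cone field, would be a natural first step.

The constants $K$ and $\mu_0$ come from compactness arguments and are not explicit. In particular we do not know whether the mass of Jupiter is below $\mu_0$.

\end{document}
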